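# Multifractality of the eigenvectors for critical power-law random band matrices with diagonal disorder

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $N\times N$ real symmetric Gaussian matrices with an independent standard Gaussian potential on the diagonal and entries of variance $g^2/(W^2+r^2)$ at distance $r$ from it. This decay is the critical one for the Anderson transition. We prove that the eigenvectors are multifractal when $g$ and $W\ge g^{21}$ are large and fixed and $N\to\infty$. For each $q>1/2$, the exponent of the averaged $q$-th inverse participation ratio at energy $E$ is $(q-1)(1-q\gamma)+o(\gamma)$ as $g\to\infty$, where $\gamma=(2\pi^4\rho(E)^2g^2)^{-1}$ and $\rho$ is the standard Gaussian density. This is the law predicted by Mirlin, Fyodorov, Dittes, Quezada and Seligman, including its constant. The proof treats the small entries as a Brownian perturbation of the large ones at every scale. Its main tool is a local law that survives reweighting by powers of the local density of states.

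## 1. Introduction and main results

### 1.1 Introduction

The structure of eigenvectors has been a central question for disordered systems since Anderson's work on localization. A standard probe is the sum $\sum_a|\psi(a)|^{2q}$, which is of order $1$ for a localized unit vector in $\mathbb R^N$ and of order $N^{1-q}$ for a flat one. Wegner [17] predicted that at the Anderson transition its average behaves like $N^{-\tau(q)}$, with a dimension $\tau(q)/(q-1)$ that varies with $q$. This property is called multifractality; see the review [7].

The standard random matrix model of the transition is the power-law random band matrix of Mirlin, Fyodorov, Dittes, Quezada and Seligman [13]. Its entries are independent Gaussians, and it is critical when their standard deviation decays like $g/r$. A non-rigorous $\sigma$-model computation gives, for real matrices with density of states $\rho$ and large $\rho g$,
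$$\tau(q)\approx(q-1)(1-q\gamma),\qquad \gamma=\frac1{2\pi^4\rho^2g^2}.\tag{1.1}$$
See [13, (50)] and [12, (22)–(23)].

The closest rigorous work is that of Fan, Yang and Yin [8]. They prove delocalization for power-law band matrices, including the critical decay, when the bandwidth is at least a small power of $N$. In that regime $\gamma\to0$, so the anomalous exponents are not visible. Von Soosten and Warzel [15] treat the hierarchical analogue on both sides of its critical point. For the Rosenzweig–Porter model, non-ergodic delocalization is proven in [16, 5], but there a single dimension is expected for all $q>1/2$. Multifractal scaling in other quantum systems is studied by Keating and Ueberschär [10]. We know of no published proof of (1.1) for a critical power-law band matrix.

In this paper we prove (1.1) for such a matrix with diagonal disorder, whose parameters do not depend on $N$.

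Our approach resembles the method used for Lévy matrices by Louvaris [11], following Aggarwal, Lopatto and Yau [1]. There the matrix is cut into large and small entries, and the small ones act as a Gaussian perturbation of variance $t$. Given only an averaged local law for the large part, the perturbation shifts the spectral parameter by $tm$, up to an error proportional to the local density of states [11, Section 5]. The $k$-th largest entry in a row of a Cauchy matrix is of order $1/k$, just as in our model. We make a similar cut at every scale and compute the accumulated effect of the resulting multiplicative errors. That effect is (1.1).

We also use the characteristic flow of the resolvent [16], and the quadratic equation for $|G_{ab}|^2$ along it, as in [6, 18, 8]. Our local law combines Wegner's spectral averaging with a resampling argument in the spirit of Chatterjee [4].

### 1.2 Main results

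**Definition 1.1.** For $g,W\ge1$ and $a,b\in\mathbb Z_N$ set
$$S_{ab}=\sum_{n\in\mathbb Z}\frac{g^2}{W^2+(a-b+nN)^2}.$$
Let $h$ be a real symmetric matrix with independent (up to symmetry) centered Gaussian entries of variance $(1+\delta_{ab})S_{ab}$. Let $V=\operatorname{diag}(v_a)$ have i.i.d. standard Gaussian entries, independent of $h$. We put $H=V+h$ and denote its eigenvalues and unit eigenvectors by $\lambda_i,\psi_i$.

With $\rho$ the standard Gaussian density, define
$$\gamma(E)=\frac1{2\pi^4\rho(E)^2g^2},\qquad \mathcal I_q(E,r)=\frac1N\,\mathbb E\sum_{i:|\lambda_i-E|\le r}\ \sum_a|\psi_i(a)|^{2q}.$$

**Theorem 1.2.** Fix a compact interval $I$, $q>1/2$ and $\delta>0$. There are $g_0,r_0>0$ such that the following holds for $g\ge g_0$, $W\ge g^{21}$, $0<r\le r_0$, $E\in I$ and all $N\ge N_0(I,q,\delta,g,W,r)$.

1. The local density of states satisfies
$$\left|\frac{\log\mathbb E\big(\operatorname{Im}(H-E-ig^2/N)^{-1}_{00}\big)^q}{\log N}-q(q-1)\gamma(E)\right|\le\frac\delta{g^2}.$$
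2. The eigenvectors satisfy
$$\left|\frac{\log\mathcal I_q(E,r)}{\log N}+(q-1)\big(1-q\gamma(E)\big)\right|\le\frac\delta{g^2}.$$

In particular, for $1<q<q'$ and large fixed $g$, the dimensions attached to $q$ and $q'$ differ by at least $(q'-q)\gamma/2$ for all large $N$. We also obtain the parabolic singularity spectrum predicted in [12, (24)].

**Corollary 1.3.** In the same setting, after changing $g_0,r_0,N_0$, put $\gamma=\gamma(E)$ and $\alpha=1-(2q-1)\gamma$. Let $\mathcal N$ count the pairs $(i,a)$ with $|\lambda_i-E|\le r$ and $N^{-\alpha-\delta\gamma}\le|\psi_i(a)|^2\le N^{-\alpha+\delta\gamma}$. These pairs contribute a fraction $1-o(1)$ of $\mathcal I_q$, and
$$\left|\frac{\log(\mathbb E\mathcal N/N)}{\log N}-\Big(1-\frac{(\alpha-1-\gamma)^2}{4\gamma}\Big)\right|\le(q+1)\delta\gamma .$$

Both statements are proven in Subsection 5.2.

**Remark 1.4.** The condition $W\ge g^{21}$ makes the potential dominate the total variance of a row, and does not affect the tail $g/r$. Our proof does not cover the profile $(1+r^2/b^2)^{-1}$ without a potential, which is the one simulated in [12]. We also do not show that the exponents converge as $N\to\infty$ at fixed $g$. The theorem locates all their limit points.

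## 2. Preliminaries and sketch of the proof

### 2.1 Preliminaries

Set $\varepsilon=1/g$. Constants $c,C$ depend only on $I$ and $q$. We assume that $g$ is large, that $W\ge g^{21}$, and that $N$ is large in terms of $g,W$. An event has *overwhelming probability* if its complement has probability $O(N^{-A})$ for every $A$.

Functions on $\mathbb Z_N$ are identified with diagonal matrices, and $|a-b|$ is the distance on $\mathbb Z_N$. We write $\|\cdot\|$ for the Euclidean or Hilbert–Schmidt norm, $\|\cdot\|_1$ for the trace norm and $\circ$ for the entrywise product. Let $m=\int\rho(v)(v-E-i0)^{-1}dv$, so that $\operatorname{Im}m=\pi\rho(E)\asymp1$.

**Definition 2.1.** For $\ell>0$ put $c_\ell=\sum_{n\in\mathbb Z}e^{-n^2/\ell^2}$ and
$$K^\ell_{ab}=c_\ell^{-1}\sum_{n\in\mathbb Z} e^{-(a-b+nN)^2/\ell^2},\qquad \varpi(\ell)=2g^2\ell^{-3}e^{-W^2/\ell^2}c_\ell,\qquad S^\ell=\int_0^\ell K^{\ell'}\varpi(\ell')\,d\ell'.$$
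Then $S^\infty=S$. Let $h^\ell$ be the symmetric Gaussian process with independent increments and variance profile $S^\ell$. Set
$$t=\frac{g^2}{N\operatorname{Im}m}+\int_\ell^\infty\varpi,\qquad z=E+\frac{ig^2}N+m\int_\ell^\infty\varpi,\qquad \eta=\operatorname{Im}z=t\operatorname{Im}m .$$

Until Subsection 5.2 we write $K=K^\ell$, $h=h^\ell$, $H=V+h^\ell$ and $G=(H-z)^{-1}$. We only consider $\ell\ge\ell_0=\log^2N$, and use $\theta=-\log t$ as time. Then $|z-E|=o(1)$, and
$$K_{00}\le C\varepsilon^2\eta,\qquad t\ell=(2\sqrt\pi+o(1))g^2\quad\text{if }\ell\le N/\log N.\tag{2.1}$$
The matrix $K$ is symmetric and stochastic. By Poisson summation,
$$K_{ab}=\sum_k\hat K_ke^{ik(a-b)},\qquad \hat K_k\ge0,\qquad \sum_k\hat K_k=K_{00}.\tag{2.2}$$
Thus $K\circ A=\sum_k\hat K_kU_kAU_k^*$ with $U_k=\operatorname{diag}(e^{ika})$, and this map has norm at most $K_{00}$ in every unitarily invariant norm. Gaussian tail bounds give, with overwhelming probability at each $\ell$,
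$$\max_a|(Kv)_a|\le\varepsilon^3,\qquad \max_a(Kv^2)_a\le2.\tag{2.3}$$

**Definition 2.2.** Set
$$x=\sqrt\eta\,Ge_0,\quad X=\operatorname{Im}G_{00},\quad p_a=\frac{|x_a|^2}X,\quad \Pi_{ab}=t|G_{ab}|^2,\quad n_a=\sum_b\Pi_{ab},$$
and, for a deterministic $f$ with $|f|\le1$,
$$u_a=\sum_bK_{ab}(G_{bb}-m),\qquad u_a^f=t\sum_bK_{ab}(GfG)_{bb}.$$
Finally, put $F=\mathbb EX^q$ and $\langle\,\cdot\,\rangle=F^{-1}\mathbb E[X^q\,\cdot\,]$.

Ward's identity gives $\|x\|^2=X$ and $(Kn)_a=1+\operatorname{Im}u_a/\operatorname{Im}m$. Also
$$\eta\|(H-z)e_0\|^{-2}\le X\le\eta^{-1}.\tag{2.4}$$
Hence $F\ge N^{-C}$, and in the expectations below we may restrict to events of overwhelming probability.

For a semimartingale $\Phi$, let $\mathcal L\Phi$ and $\mathcal V\Phi$ denote its drift and quadratic variation per unit of $\theta$.

**Lemma 2.3.** We have
$$dG=-G\,dH\,G+t\,G(u+K\circ G)G\,d\theta.\tag{2.5}$$
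Let $\varphi\ge0$ and $|f|\le1$ be deterministic, and let $\Xi=\sqrt\eta\,G\varphi^{1/2}$ have rows $\Xi_a$. Then $\Phi=\operatorname{Tr}\Xi^*f\Xi$ satisfies
$$\mathcal L\Phi=-\Phi+\sum_a\|\Xi_a\|^2(K\Pi f)_a+O\big(\|\Xi\|\|u\Xi\|+\varepsilon^2\|\Xi\|^2\big),\qquad \mathcal V\Phi\le C\varepsilon^2\|\Xi\|^4.\tag{2.6}$$
For $f=1$ the sum of the first two terms is absorbed by the error. Moreover, $B_f=x^Tfx$ satisfies
$$\mathcal LB_f=-B_f+O\big(\|x\|(\|ux\|+\|u^fx\|)+\varepsilon^2X\big),\qquad \mathcal VB_f\le C\varepsilon^2X^2.\tag{2.7}$$

*Proof.* Apply Itô's formula with $dz=-tm\,d\theta$ and
$$dH\,A\,dH=t\Big(\operatorname{diag}\big(\textstyle\sum_bK_{ab}A_{bb}\big)+K\circ A^T\Big)d\theta.$$
The terms containing $\circ$ are bounded by (2.1), (2.2) and $\|G\|_{op}\le1/\eta$. The quadratic variation rate of $\operatorname{Tr}(M\,dH)$ is at most $2tK_{00}\|M\|^2$. ∎

### 2.2 Sketch of the proof

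The matrix $h^\ell$ carries the large entries. The missing small entries are represented by the shift in $z$. A box of length $\ell$ has about $\ell\eta\asymp g^2$ states in the energy window. This number does not grow with $N$, so the local law cannot hold with overwhelming probability. We prove it directly under the weighted measure $\langle\cdot\rangle$.

- **First step.** We show that $u=O(\varepsilon)$ in weighted mean square. It follows that the growth of $F$ is governed by the quadratic variation of $X$, that is, by $\sum K_{ab}p_ap_b$. This is Section 3.
- **Second step.** We show that $p$ and $\Pi$ live on the scale $\ell$, uniformly over the $\log N$ scales of the flow. This is Section 4.
- **Third step.** We let $g\to\infty$ at a given scale. The rescaled $\Pi$ solves a Riccati equation, and the second step selects one solution. This determines $p$ and the constant $\gamma$. This is Section 5.

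## 3. Weighted local law

In this section $\ell\ge\ell_0$ is arbitrary, and all bounds are uniform in $\ell$.

### 3.1 Statement of the weighted local law

Let $\partial_y$ be the derivative in $v_y$ and $\partial_{yb}$ the derivative in $h_{yb}=h_{by}$. For a function $\Phi$ of $H$ put
$$|\nabla\Phi|=\sum_y|\partial_y\Phi|+\frac{\sqrt W}g\sum_y\Big(\sum_bS_{yb}|\partial_{yb}\Phi|^2\Big)^{1/2}.$$

**Definition 3.1.** Let $(d_a)_{a\in\mathbb Z_N}$ be nonnegative functions of $H$, given by polynomials of degree at most $4$ in the entries of $G,\bar G$. Put $D=\sum_ad_a$. The family is *admissible* if $N^{-C}X\le D\le N^C$ and, for every constant vector $\beta\in\mathbb C^N$,
$$\Big|\nabla\sum_a\beta_ad_a\Big|\le\frac{Cg}\eta\Big(D\sum_ad_a|\beta_a|^2\Big)^{1/2}.\tag{3.1}$$

If the first variation of $\Phi$ is $\operatorname{Tr}(M\,\delta H)$, then
$$|\nabla\Phi|\le C\|M\|_1.\tag{3.2}$$
Indeed, it suffices to take $M$ of rank one and use Cauchy–Schwarz with $\sum_bS_{yb}\le Cg^2/W$.

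Since $\delta\Xi=-G\,\delta H\,\Xi$, the families $|x_a|^2$ and $\|\Xi_a\|^2$ satisfy (3.1). So do constant families. If $d$ and $d'$ satisfy (3.1), then so do $d_a+d_a'$ and $D'd_a$, by the product rule.

**Theorem 3.2.** For every admissible family and every deterministic $f$ with $|f|\le1$,
$$\mathbb E\Big[D^{q-1}\sum_ad_a\big(|u_a|^2+|u_a^f|^2\big)\Big]\le C\varepsilon^2\,\mathbb ED^q.$$

The proof is in Subsection 3.4.

### 3.2 Averaging over one diagonal entry

Let $G^{(y)}$ be the resolvent of the minor without the index $y$, extended by zero. By Schur's formula,
$$G_{yy}=\frac1{v_y-\zeta_y},\qquad \zeta_y=z-h_{yy}+\sum_{a,b\ne y}h_{ya}G^{(y)}_{ab}h_{by},\qquad G=G^{(y)}+G_{yy}\mathbf a\mathbf a^T.$$
Here $\zeta_y$ and the vector $\mathbf a$ do not depend on $v_y$, and $\eta\|\mathbf a\|^2=\operatorname{Im}\zeta_y$.

Call $y$ *good* if $|\zeta_y-E|\le\varepsilon^3$, and *bad* otherwise. Let $\chi_y$ be the indicator that $y$ is bad, and put $\omega_y=\varepsilon^3+(1+|v_y|)\chi_y$. We write $\mathbb E_y$ for the expectation over $v_y$.

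**Lemma 3.3.** Let $D,P,R$ be polynomials of degree at most $8$ in the entries of $G,\bar G$, with $D>0$ and $|P|^2\le D|R|$. Let $w=D^{q-1}P$, and let $\mu$ be $G_{yy}-m$ or $t(GfG)_{yy}$. Then
$$|\mathbb E_y[\mu w]|\le C\,\mathbb E_y\Big[\omega_y|w|+D^{q-1}|\partial_yP|+D^{q-3/2}|R|^{1/2}|\partial_yD|\Big].$$
If $\mu=G_{yy}-m$ and $P$ does not involve $\bar G$, the middle term may be multiplied by $\varepsilon^3$.

*Proof.* Write $v=v_y$, $\zeta_y=\xi+i\kappa$ and $s=G_{yy}$. Then $\mu=s-m$ or $\mu=c'\kappa s^2$, with $c'$ bounded and independent of $v$. Put $r=(1+|\xi|)^{-1}$ and $J=[\xi-r,\xi+r]$.

Outside $J$ we have $|s|\le2+|v|$. If $\kappa>r$, this holds everywhere and $y$ is bad, so the lemma follows. Assume $\kappa\le r$. On $J$ we have $\rho\asymp\rho(\xi)$ and $1/r\le2+|v|$. A superscript $\circ$ will denote the value at $v=\infty$.

*A general bound.* Suppose $|\tilde w-\tilde w^\circ|\le A|\kappa s|^\vartheta$ for a fixed $\vartheta>0$. We claim that
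$$|\mathbb E_y[\mu\tilde w]|\le C\,\mathbb E_y[\omega_y|\tilde w|]+C\rho(\xi)A.\tag{3.3}$$
Note that $|\kappa s|\le1$ and $\int|s||\kappa s|^\vartheta dv\le C$.

If $y$ is good, then $\rho(\xi)\ge c$. Also $|\mathbb E_y\mu|\le C\varepsilon^3$, because the Stieltjes transform of $\rho$ has bounded derivatives on the closed upper half-plane. Since $|\tilde w^\circ|\le\mathbb E_y|\tilde w|+A$, we get (3.3).

If $y$ is bad, only the integral over $J$ needs attention. There $|\rho(v)-\rho(\xi)|\le C\rho(\xi)|v-\xi|/r$. Together with $|\int_Js\,dv|\le\pi$ and $\int\kappa|s|^2dv=\pi$, this gives $|\int_J\rho\mu|\le C\rho(\xi)$. Finally,
$$\rho(\xi)|\tilde w^\circ|\le Cr^{-1}\mathbb E_y[\mathbf 1_J|\tilde w|]+\rho(\xi)A,$$
which proves (3.3).

*Trigonometric polynomials.* As $v$ varies, $\kappa s$ runs over a fixed circle through $0$, and $|v-\xi|\le\kappa$ corresponds to half of it. The functions $D,P,R$ are trigonometric polynomials of bounded degree in the angle. Let $D_*,P_*,R_*$ be their maximal moduli, and $D_*',P_*'$ those of their angular derivatives.

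By compactness, such a polynomial is comparable to its maximum outside a set of arbitrarily small prescribed measure. Hence
$$\begin{aligned}\rho(\xi)D_*^{q-1}P_*'&\le C\,\mathbb E_y[D^{q-1}|\partial_yP|],\\ \rho(\xi)D_*^{q-3/2}R_*^{1/2}D_*'&\le C\,\mathbb E_y[D^{q-3/2}|R|^{1/2}|\partial_yD|].\end{aligned}\tag{3.4}$$

*Case 1: $\min D<D_*/2$.* Then $D_*'\ge cD_*$. By homogeneity assume $D_*=R_*=1$, and put $\lambda=|\kappa s|$. We have $|P|\le D^{1/2}$ and $|D-D^\circ|+|P-P^\circ|\le C_1\lambda$.

If $\max(D,D^\circ)\le2C_1\lambda^{1/2}$, then $|w|+|w^\circ|\le C\lambda^{(q-1/2)/2}$. Otherwise $D\asymp D^\circ\ge c\lambda^{1/2}$, and $|w-w^\circ|\le C\lambda D^{q-3/2}\le C\lambda^{1/2}$. So (3.3) and the second line of (3.4) prove the lemma, without the middle term.

*Case 2: $\min D\ge D_*/2$.* Write $w=w_1+w_2$ with $w_1=(D^\circ)^{q-1}P$. Then $|w_1|+|w_2|\le C|w|$, and
$$|w_1-w_1^\circ|\le C|\kappa s|D_*^{q-1}P_*',\qquad |w_2|\le C|\kappa s|D_*^{q-3/2}R_*^{1/2}D_*'.$$
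The first assertion follows from (3.3) and (3.4).

For the second assertion it remains to treat $w_1$ when $P=\sum_jc_js^j$. Equivalence of norms on $r/2\le v-\xi\le r$ gives
$$\sum_j|c_j|r^{-j}\le Cr^{-1}\int_J|P|\,dv.$$
If $y$ is bad, deform $J$ to the lower semicircle, on which $|\rho|\le C\rho(\xi)$ and $|s|\le1/r$. This gives $|\int_J\rho(s-m)P|\le C\mathbb E_y[\omega_y|P|]$.

If $y$ is good, then $|c_0|\le C\mathbb E_y|P|$ and $|\mathbb E_y(s-m)|\le C\varepsilon^3$. For $j\ge1$ we have $|\mathbb E_y[(s-m)s^j]|\le C$ and $|c_j|\le C\kappa^jP_*'\le C\varepsilon^3\mathbb E_y|\partial_yP|$. Summing over $j$ completes the proof. ∎

### 3.3 Bad sites

**Lemma 3.4.** For an admissible family, $\Omega=\sum_ad_a(K\omega)_a^2$ satisfies $\mathbb E[D^{q-1}\Omega]\le C\varepsilon^6\,\mathbb ED^q$.

*Proof.* Put $w_y=D^{q-1}\sum_aK_{ay}d_a$, so that $\sum_yw_y=D^q$. By (2.3) and Cauchy–Schwarz, it suffices to show that $\sum_y\mathbb E[\chi_yw_y]\le C\varepsilon^6\mathbb ED^q$. From (2.1), (2.2) and (3.1),
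$$\sum_b\max_y|\partial_bw_y|\le C\varepsilon D^q,\qquad \sum_y\Big(\sum_bS_{yb}|\partial_{yb}w_y|^2\Big)^{1/2}\le CW^{-1/2}D^q.\tag{3.5}$$

Let $\Sigma=\operatorname{diag}(S^\ell_{yb})_{b\ne y}$, let $\tilde G=(H^{(y)}-z-i\lambda\Sigma)^{-1}$, and put $M(\lambda)=\Sigma^{1/2}\tilde G\Sigma^{1/2}$. By Markov's inequality, the probability over the $y$-th row of $h$ that $y$ is bad is at most
$$Cg^3\big(\min(1,\|M(0)\|_1)+g/W\big)\le Cg^3\big(\|M(1)\|_1+g/W\big).$$
Here we used $M(0)=(1+iM(1))^{-1}M(1)$.

Apply to this row the Gaussian inequality $\mathbb E|\Phi-\mathbb E\Phi|\le\sqrt{\pi/2}\,\mathbb E\|\operatorname{grad}\Phi\|$ from [14]. With (3.5) it yields
$$\sum_y\mathbb E[\chi_yw_y]\le Cg^3\sum_y\mathbb E\big[w_y\|M(1)\|_1\big]+CW^{-1/2}\mathbb ED^q.\tag{3.6}$$

We have $M'=iM^2$, $M(\infty)=0$ and $\lambda\|M\|^2\le\operatorname{Tr}\operatorname{Im}M$. Therefore
$$\|M(1)\|_1\le\sum_{b\ne y}S^\ell_{yb}\int_1^\infty\operatorname{Im}\tilde G_{bb}\,\frac{d\lambda}\lambda .$$
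Now $\operatorname{Im}\tilde G_{bb}\le(\lambda S^\ell_{yb})^{-1}$ and $\int\operatorname{Im}\tilde G_{bb}\,dv_b=\pi$. Since $\rho$ decreases away from $0$, the fundamental theorem of calculus gives
$$\sup_{v_b}\rho(v_b)w_y\le C\,\mathbb E_b[w_y+|\partial_bw_y|].$$
Integrating in $\lambda$, and using $S(1+\log(1/S))\le CS^{3/4}$ for $S\le1$, we obtain
$$\mathbb E\big[w_y\|M(1)\|_1\big]\le C\sum_bS_{yb}^{3/4}\,\mathbb E[w_y+|\partial_bw_y|].$$
Finally, $\sum_bS_{yb}^{3/4}\le Cg^{3/2}W^{-1/2}$. By (3.5), the right side of (3.6) is at most $Cg^{9/2}W^{-1/2}\mathbb ED^q\le C\varepsilon^6\mathbb ED^q$. ∎

### 3.4 Proof of Theorem 3.2

Write
$$Z=\sum_ad_a|u_a|^2=\sum_y(G_{yy}-m)P_y,\qquad P_y=\sum_aK_{ay}d_a\bar u_a.$$
Lemma 3.3 applies with $R=K_{00}^2Z$. Ward's identity gives
$$\sum_y\big(|\partial_yu_a|+|\partial_yu_a^f|\big)\le C\eta^{-1}(1+|u_a|).$$
Condition (3.1) holds pointwise in $H$, so we may use it with $\beta_a$ frozen at $e^{ika}\bar u_a$. Together with (2.1) and (2.2), this gives
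$$\sum_y\omega_y|P_y|\le(\Omega Z)^{1/2},\qquad \sum_y|\partial_yP_y|\le C\varepsilon(DZ)^{1/2}+C\varepsilon^2D,\qquad K_{00}\sum_y|\partial_yD|\le C\varepsilon D.$$
By Lemmas 3.3 and 3.4, the number $A=\mathbb E[D^{q-1}Z]$ satisfies
$$A\le C\varepsilon(A\,\mathbb ED^q)^{1/2}+C\varepsilon^2\mathbb ED^q.$$
This proves the bound for $u$. For $u^f$ repeat the argument with $\mu=t(GfG)_{yy}$. The only additional term is $C\varepsilon^2\mathbb E[D^{q-1}(DZ)^{1/2}]$, which has just been bounded. ∎

### 3.5 Evolution of the moments

Put $P_y=\sum_aK_{ay}x_a^2$ and $\mathcal A=\max_y|P_y|/(K_{00}X)$. Note that $\mathcal A\le1$.

**Proposition 3.5.** We have
$$\frac{d\log F}{d\theta}=\frac{q(q-1)}2\,\frac t{\eta^2}\Big\langle\sum_{a,b}K_{ab}p_ap_b\Big\rangle+O\big(\varepsilon^3+\varepsilon^2\langle\mathcal A^{1/2}\rangle\big).$$
In particular, $|d\log F/d\theta|\le C\varepsilon^2$.

*Proof.* By (2.5),
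$$\mathcal LX=\frac t\eta\operatorname{Im}\sum_y\Big((G_{yy}-m)P_y-\tfrac12\partial_yP_y\Big),\qquad \mathcal VX=\frac t{\eta^2}\sum_{a,b}K_{ab}\big(|x_a|^2|x_b|^2-\operatorname{Re}x_a^2x_b^2\big).$$
The second part of $\mathcal VX$ is $O(\varepsilon^2X^2\mathcal A)$. By Itô's formula for $X^q$, it remains to bound $\mathbb E[X^{q-1}\mathcal LX]$. We use $\sum_y|\partial_yX|\le X/\eta$ and $\sum_y|\partial_yP_y|\le C\varepsilon^2X$.

Apply the last assertion of Lemma 3.3 with $D=X$ and $R=K_{00}P_y$, and Lemma 3.4 with $d_a=|x_a|^2$. This gives
$$\Big|\mathbb E\sum_yX^{q-1}(G_{yy}-m)P_y\Big|\le C\big(\varepsilon^3+\varepsilon^2\langle\mathcal A^{1/2}\rangle\big)F.$$
Gaussian integration by parts gives
$$\mathbb E\sum_yX^{q-1}\partial_yP_y=\mathbb E\sum_aX^{q-1}x_a^2(Kv)_a-(q-1)\,\mathbb E\sum_yX^{q-2}P_y\partial_yX.$$
By (2.3), this is $O(\varepsilon^3+\varepsilon^2\langle\mathcal A\rangle)F$. ∎

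## 4. Spatial bounds for the resolvent

We now show that $p$ and $\Pi$ do not spread beyond the scale $\ell$. Throughout this section $\ell\le N/\log N$.

Fix a real function $f$ with $f_0=0$. Put $f'_c=f_{c+1}-f_c$, and assume $N^{-2}\le\|f'\|^2\le1$. Define
$$\sigma=\frac{g^2}t\|f'\|^2\asymp\ell\|f'\|^2,\qquad \Gamma=\frac tg[f,G],\qquad Y=\|fx\|^2,$$
$$\mathcal E_a=\|\Gamma_a\|^2=\frac t{g^2}\sum_b\Pi_{ab}(f_a-f_b)^2,\qquad \mathcal E=\sum_a\mathcal E_a.$$

**Theorem 4.1.** If $\log^{40}N\le\ell\le N/\log N$, then $\langle(Y/X+\mathcal E)^q\rangle\le C\sigma^q$.

Let $\nu$ be the probability vector proportional to $\sum_c|f'_c|^2e^{-|a-c|/\ell}$, and put $\Theta=1+\sum_a\nu_a|u_a|^2$.

**Lemma 4.2.** We have
$$\begin{aligned}\mathcal L\mathcal E&\le(\tfrac14+C\varepsilon^2)\mathcal E+C\|\Gamma\|\|u\Gamma\|+C\sigma\Theta,\\ \mathcal LY&\le(\tfrac18+C\varepsilon)Y+CX(\mathcal E+\sigma\Theta)+C\|fx\|\big(\|ufx\|+g\|\Gamma\|\|ux\|\big),\\ \mathcal V\mathcal E&\le C\varepsilon^2\mathcal E(\mathcal E+\sigma),\qquad \mathcal VY\le C\varepsilon^2Y(Y+\sigma X+g^2\mathcal EX).\end{aligned}$$

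*Proof.* We first record that $K_{ab}(f_a-f_b)^2\le CK_{00}\sigma$, and that
$$\max_a\sum_bK_{ab}n_b(f_a-f_b)^2+\frac1\ell\sum_{a,b}K_{ab}n_an_b(f_a-f_b)^2\le C\sigma\Theta.\tag{4.1}$$
Indeed, $(f_a-f_b)^2\le|a-b|\sum_c|f'_c|^2$, where $c$ runs over the shortest arc from $a$ to $b$. For such $c$ we have $K_{ab}|a-b|\le Ce^{-|a-c|/\ell}e^{-|c-b|/\ell}$. Moreover,
$$\sum_be^{-|b-c|/\ell}n_b\le C\sum_ae^{-|a-c|/\ell}(Kn)_a,\qquad (Kn)_a\le1+C|u_a|.$$
Jensen's inequality now gives (4.1).

The first variations of $\Gamma$ and $fx$ are
$$\begin{aligned}\delta\Gamma&=-G\,\delta H\,\Gamma-\Gamma\,\delta H\,G-\tfrac tg\,G[f,\delta H]G,\\ \delta(fx)&=-G\,\delta H\,fx-\tfrac gt\,\Gamma\,\delta H\,x-G[f,\delta H]x.\end{aligned}\tag{4.2}$$
The quadratic variation rate of $\operatorname{Tr}(M\,dH)+\operatorname{Tr}(M'[f,dH])$ is at most $CtK_{00}(\|M\|^2+\sigma\|M'\|^2)$. This gives the two bounds on $\mathcal V$.

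Consider $\mathcal L\mathcal E$. The factor $t^2$ contributes $-2\mathcal E$. The drift in (2.5) changes $\Gamma$ at the rate
$$t\big(\Gamma(u+K\circ G)G+G(u+K\circ G)\Gamma+G(K\circ\Gamma)G\big).$$
Since $\Gamma^T=-\Gamma$, this has norm at most $C(\|u\Gamma\|+\varepsilon^2\|\Gamma\|)$. The Itô correction is
$$\frac t{g^2}\sum_{i,a,b,j}\Pi_{ia}K_{ab}\Pi_{bj}(f_i-f_j)^2+\frac{t^3}{g^2}\sum_k\hat K_k\|[f,GU_k\bar G]\|^2.$$
The second sum is at most $C\varepsilon^2\mathcal E$. In the first we use
$$(f_i-f_j)^2\le\tfrac98\big((f_i-f_a)-(f_j-f_b)\big)^2+9(f_a-f_b)^2.$$
Because $\Pi$ is symmetric, the mixed term in the first square is a negative multiple of $\sum_{a,b}J_aK_{ab}J_b$, where $J_a=\sum_i\Pi_{ia}(f_i-f_a)$. It is nonpositive by (2.2). So the first sum is at most $\frac94\sum_a\mathcal E_a(Kn)_a+C\sigma\Theta$, which proves the bound on $\mathcal L\mathcal E$.

Similarly,
$$\mathcal LY=-Y+\sum_a|x_a|^2(K\Pi f^2)_a+2t\operatorname{Re}\,(fx)^*fG(u+K\circ G)x+t\sum_k\hat K_k\|f\bar GU_k^*x\|^2.$$
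From $f_i^2\le\frac98f_a^2+18(f_b-f_a)^2+18(f_i-f_b)^2$, (2.1) and (4.1),
$$(K\Pi f^2)_a\le\tfrac98f_a^2(Kn)_a+C\sigma\Theta+C\mathcal E.$$
In the last two terms of $\mathcal LY$, commute $f$ to the right. This gives
$$t\|fGux\|\le C\|ufx\|+g\|\Gamma\|\|ux\|,\qquad t\|fG(K\circ G)x\|\le C\varepsilon^2(\|fx\|+g\|\Gamma\|\|x\|),$$
and bounds the final sum by $C(\varepsilon^2Y+\mathcal EX)$. ∎

*Proof of Theorem 4.1.* For a constant $1\le\Lambda\le g$ to be chosen, set
$$d_a=|f_ax_a|^2+(\Lambda\mathcal E+\sigma)|x_a|^2+X(\Lambda\mathcal E_a+\sigma\nu_a),\qquad D=Y+2X(\Lambda\mathcal E+\sigma).$$

We check that this family is admissible, uniformly in $\Lambda$. Since $S_{yb}\le Cg^2|y-b|^{-2}$, the Hardy–Littlewood maximal inequality gives
$$\sum_y\max_bS_{yb}(f_y-f_b)^2\le Cg^2\|f'\|^2.$$
As $W\le\ell$, a variation $\operatorname{Tr}(M'[f,\delta H])$ therefore contributes at most $C\sqrt\sigma\|M'\|$ to $|\nabla\cdot|$. By (3.2) and (4.2),
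$$\begin{aligned}\Big|\nabla\sum_a\beta_a\mathcal E_a\Big|&\le C\eta^{-1}\|\beta\Gamma\|\big(\|\Gamma\|+\varepsilon\sqrt\sigma\big),\\ \Big|\nabla\sum_a\beta_a|f_ax_a|^2\Big|&\le C\eta^{-1}\|\beta fx\|\big(\|fx\|+\sqrt\sigma\|x\|+g\|\Gamma\|\|x\|\big).\end{aligned}$$
These bounds and the product rule give (3.1).

Put $Z=\sum_ad_a|u_a|^2$. Lemma 4.2, and (2.6) for $X$, give
$$\mathcal LD\le\big(\tfrac14+C\Lambda^{-1}\big)D+C\Lambda(\sigma X+Z)+Cg\Lambda^{-1/2}(DZ)^{1/2},\qquad \mathcal VD\le C\Lambda^{-1}D^2.$$
By Theorem 3.2,
$$\frac d{d\theta}\mathbb ED^q\le q\big(\tfrac14+C\Lambda^{-1/2}\big)\mathbb ED^q+C\Lambda\,\mathbb E[D^{q-1}\sigma X].$$
Fix $\Lambda$ so that $C\Lambda^{-1/2}\le1/8$. For the last term, use Young's inequality if $q>1$, and $D\ge\sigma X$ if $q\le1$. The right side is then at most $\frac q2\mathbb ED^q+C\sigma^qF$.

Now $\sigma$ is proportional to $e^\theta$, and $|(\log F)'|\le C\varepsilon^2$. Hence $\mathcal R=\mathbb ED^q/(\sigma^qF)$ satisfies
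$$\mathcal R'\le-\tfrac q4\mathcal R+C.$$

At $\ell=\ell_0$, with overwhelming probability,
$$\|[f,h]\|^2\le\log^2N\sum_{a,b}S^{\ell_0}_{ab}(f_a-f_b)^2\le Cg^2\sigma\log^2N.$$
Since $[f,G]=-G[f,h]G$ and $fx=-G[f,h]x$, this gives $D\le\sigma X\log^7N$. So initially $\mathcal R\le2\log^{7q}N$, and therefore $\mathcal R\le C$ once $\ell\ge\log^{40}N$. ∎

## 5. Establishing multifractality

It remains to evaluate the two averages in Proposition 3.5.

### 5.1 The limiting profile

**Proposition 5.1.** For every $\delta>0$ there is $g_0$ such that, for $g\ge g_0$, $W\ge g^{21}$ and large $N$,
$$\langle\mathcal A\rangle+\Big|\Big\langle\ell\sum_{a,b}K_{ab}p_ap_b\Big\rangle-2\pi^{-3/2}\Big|\le\delta,$$
uniformly in $E\in I$ and $\log^{41}N\le\ell\le N/\log N$.

*Proof.* Otherwise there is a sequence of counterexamples, at scales $\ell=L$, along which $g\to\infty$ and $N$ is as large as we wish in terms of $g,W$. All limits below are along this sequence.

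Use the time $s=t(L)/t\in(0,1]$, so that $\ell/L\to s$ and $d\theta=ds/s$. Let $\mathbb P_s$ be the law of the flow weighted by $X_s^q/F(s)$. Identify $\mathbb Z_N$ with the integers in $(-N/2,N/2]$.

*Step 1: change of weight.* Fix $s_0>0$. Under $\mathbb P_{s_0}$, the increments of $H$ after $s_0$ have their original law. By Proposition 3.5, $F(s)/F(s_0)\to1$ uniformly on $[s_0,1]$.

Stop the flow when $X_s/X_{s_0}$ leaves $(1/2,2)$. Before this time, the $\mathbb P_{s_0}$-expectation of a nonnegative observable at time $s$ is at most $C$ times its $\mathbb P_s$-expectation. Theorem 3.2 with $d_a=|x_a|^2$ and (2.6) show that the drift and the quadratic variation of the stopped process $\log X$ tend to zero.

Thus $X_s/X_{s_0}\to1$ uniformly on $[s_0,1]$, in probability. By Scheffé's lemma, the total variation distance between $\mathbb P_s$ and $\mathbb P_{s_0}$ tends to zero. So convergence in probability does not depend on which $\mathbb P_s$ is used.

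The same argument applied to (2.7) gives $B_f(1)=s_0B_f(s_0)+o(X)$ in probability, for any deterministic sequence $f$ with $|f|\le1$. Since $|B_f|\le X$ and $s_0$ is arbitrary, $\sup_f\langle|B_f|/X\rangle\to0$ at $s=1$. By (2.2), $\langle\mathcal A\rangle\to0$.

*Step 2: the limiting equations.* For a site $c$, take $\varphi_b=K_{cb}$ in the definition of $\Xi$, and put $\Upsilon=1+\|\Xi\|^2\le C+|u_c|$. Theorem 3.2 with $d_a=X(\|\Xi_a\|^2+\delta_{ac})$ gives
$$\big\langle\Upsilon^{q-1}(\|u\Xi\|^2+|u_c|^2)\big\rangle\le C\varepsilon^2\langle\Upsilon^q\rangle.$$
Since $\Upsilon^q\le C+\Upsilon^{q-1}|u_c|^2$, the left side is $O(\varepsilon^2)$. As $q-1>-1/2$, it follows that $\langle\Upsilon^{3/2}\rangle\le C$. Cauchy–Schwarz then gives
$$\big\langle\|\Xi\|\|u\Xi\|+|u_c|\big\rangle\le C\varepsilon.\tag{5.1}$$

Define the random measures
$$\mu_s=L^{-1}\sum_{a,b}\Pi_{ab}\,\delta_{(a/L,b/L)},\qquad p_s=\sum_ap_a\,\delta_{a/L}.$$
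After rescaling, $LK$ converges to the kernel $k_s(y)=e^{-y^2/s^2}/(\sqrt\pi s)$.

By (5.1), $(Kn)_c\to1$ in mean, uniformly in $c$. In particular, the marginal of $\mu_s$ has bounded expected mass on unit intervals. By Wiener's approximation theorem, linear combinations of translates of $k_s$ approximate every $\varphi\in C_c(\mathbb R)$ in the norm $\sum_j\sup_{[j,j+1]}|\cdot|$. Hence the marginals of $\mu_s$ converge vaguely to Lebesgue measure.

Let $\varphi,f\in C_c(\mathbb R)$ be nonnegative, and evaluate them at $a/L$. On $[s_0,1]$ we have $\varphi(b/L)/L\le C_{\varphi,s_0}K_{0b}$. So (5.1) controls the errors in (2.6) for $\Xi=\sqrt{\eta/L}\,G\varphi^{1/2}$.

First use (2.6) with $f=1$, stopping when $\|\Xi\|^2$ exceeds a large constant. This shows that $\mu_s(\varphi\otimes1)$ is constant on $[s_0,1]$ up to $o(1)$. Then (2.6) gives, uniformly on $[s_0,1]$ and in probability,
$$\begin{aligned}s\mu_s(\varphi\otimes f)-s_0\mu_{s_0}(\varphi\otimes f)&=\int_{s_0}^sL^{-1}\varphi^T\Pi K\Pi f\,ds'+o(1),\\ sp_s(f)-s_0p_{s_0}(f)&=\int_{s_0}^sp^TK\Pi f\,ds'+o(1).\end{aligned}\tag{5.2}$$
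The integrands are at most $LK_{00}$ times products of marginal masses. So $(\mu_s,p_s)_{0<s\le1}$ is tight as a vaguely continuous path. We pass to a subsequential limit in law under $\mathbb P_1$.

For nonzero $\varphi\in C_c^\infty$, Theorem 4.1 applied to $\varphi(\cdot/L)-\varphi(0)$ gives, at each fixed $s$,
$$\Big\langle\Big(s^{-2}\iint(\varphi(y)-\varphi(y'))^2d\mu_s+s^{-1}\int(\varphi-\varphi(0))^2dp_s\Big)^q\Big\rangle\le C\|\varphi'\|_{L^2}^{2q}.\tag{5.3}$$
Taking wide cutoff functions shows that neither $p_s$ nor $\mu_s(f\otimes\cdot)$ loses mass at infinity. Hence the integrands in (5.2) converge at each $s$.

The limit $\mu_s$ is symmetric. Its marginals are Lebesgue almost surely at each $s$, and by continuity are bounded by Lebesgue measure for all $s$. It is therefore the kernel of a self-adjoint contraction $T_s$ on $L^2(\mathbb R)$. Writing $k_s$ also for the convolution operator, (5.2) becomes
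$$(sT_s)'=T_sk_sT_s,\qquad (sp_s(f))'=p_s(k_sT_sf).\tag{5.4}$$
The second equation extends by density to $f\in L^2\cap C_0$.

By Fatou's lemma, (5.3) holds in the limit. Consequently, as $s\to0$,
$$(\varphi,(1-T_s)\varphi)=O(s^2),\qquad p_s\to\delta_0\qquad\text{in probability},\tag{5.5}$$
where $(\cdot,\cdot)$ is the scalar product of $L^2(\mathbb R)$.

*Step 3: solving the equations.* Let $\Delta_s$ be the Fourier multiplier
$$\Delta_s(k)=\frac1s+\int_0^s\big(1-e^{-r^2k^2/4}\big)\frac{dr}{r^2}.$$
We claim that $A_s=sT_s$ equals $\Delta_s^{-1}$.

For $s_0<s$ put $B=s_0\int_{s_0}^sk_r\,r^{-2}dr$. Then $0\le B\le1$, and the multiplier $(1-B)/s_0$ increases to $\Delta_s$ as $s_0\to0$. By (5.4), the operator $Q=A_s-T_{s_0}(s_0+BA_s)$ solves $Q'=Qk_sA_s/s^2$ and vanishes at $s_0$. Hence $Q=0$.

Take a real unit vector $f\in L^2$, and put $\psi=A_sf$ and $\phi=s_0f+B\psi$. Then $\psi=T_{s_0}\phi$, so
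$$(1-T_{s_0})\phi=s_0f-(1-B)\psi.$$
Since $B(1-B)\ge0$ and $\|\psi\|\le1$, this gives $(\phi,(1-T_{s_0})\phi)\le3s_0$.

Now use Cauchy–Schwarz for the nonnegative form $1-T_{s_0}$, together with (5.5). For $\varphi\in C_c^\infty$,
$$(\varphi,f)-\big(s_0^{-1}(1-B)\varphi,\psi\big)=s_0^{-1}(\varphi,(1-T_{s_0})\phi)=O(s_0^{1/2})\quad\text{in probability}.$$
Letting $s_0\to0$ gives $A_s\Delta_s\varphi=\varphi$. Since $\Delta_s(k)\asymp1+|k|$, the space $\Delta_sC_c^\infty$ is dense in $L^2$. The claim follows.

For a Schwartz function $f$ set $f_s=\Delta_s\Delta_1^{-1}f$. We have $\partial_s\Delta_s=-k_s/s^2$, so (5.4) shows that $sp_s(f_s)$ is constant. As $s\to0$, $sf_s\to\Delta_1^{-1}f$ uniformly and $p_s\to\delta_0$. Thus $p_1$ has Fourier transform $1/\Delta_1$.

Direct computation gives
$$\Big(\frac k{\Delta_1(k)}\Big)'=\frac{e^{-k^2/4}}{\Delta_1(k)^2},\qquad \lim_{|k|\to\infty}\frac{\Delta_1(k)}{|k|}=\int_0^\infty\frac{1-e^{-r^2/4}}{r^2}dr=\frac{\sqrt\pi}2.$$
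Therefore, in probability,
$$L\sum_{a,b}K_{ab}p_ap_b\longrightarrow\frac1{2\pi}\int\frac{e^{-k^2/4}}{\Delta_1(k)^2}dk=2\pi^{-3/2}.$$
The left side is bounded, so its mean converges too. Together with Step 1, this contradicts the choice of the sequence. ∎

### 5.2 Proof of Theorem 1.2

*First part.* By (2.1) and Propositions 3.5 and 5.1, for large $g$ and $\log^{41}N\le\ell\le N/\log N$, the derivative $d\log F/d\theta$ is within $\delta/(2g^2)$ of
$$\frac{q(q-1)}2\cdot\frac{2\pi^{-3/2}}{\pi^2\rho(E)^2\cdot2\sqrt\pi g^2}=q(q-1)\gamma(E).$$
This range has length $(1+o(1))\log N$ in $\theta$. The rest of $[\ell_0,\infty)$ has length $O(\log\log N)$, and there the derivative is bounded. By (2.4), $\log F=O(\log\log N)$ at $\ell_0$. At $\ell=\infty$ we have the matrix of Definition 1.1 and $z=E+ig^2/N$. This proves the first part.

*Second part.* Now $H$ is the full matrix and $\eta=g^2/N$. We use the generalized Minami estimate [2, 3, 9]. It states that if $A$ is a deterministic real symmetric matrix and $V$ is diagonal with i.i.d. entries of bounded density $\rho$, then for every interval $J$,
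$$\mathbb P(A+V\text{ has at least }k\text{ eigenvalues in }J)\le\frac{(\pi\|\rho\|_\infty N|J|)^k}{k!}.$$
Condition on $h$. With overwhelming probability, every interval of length $\eta$ within distance $1$ of $I$ contains at most $\log N$ eigenvalues. We work on this event.

Put $\mathcal T=\sum_{|\lambda_i-E|\le r}|\psi_i(0)|^{2q}$. By translation invariance, $\mathcal I_q=\mathbb E\mathcal T$. Also set
$$\mathcal X(E')=\eta\operatorname{Im}(H-E'-i\eta)^{-1}_{00}=\sum_iw_i|\psi_i(0)|^2,\qquad w_i=\frac{\eta^2}{(\lambda_i-E')^2+\eta^2}.$$
Keeping only the eigenvalues within $\eta/2$ of $E'$ gives
$$\eta\mathcal T\le C\log N\int_{|E'-E|\le2r}\mathcal X(E')^q\,dE'.$$

Conversely, let $|E'-E|\le r/2$. The eigenvalues with $|\lambda_i-E|>r$ contribute at most $4\eta^2/r^2$ to $\mathcal X$. For the others, use subadditivity if $q\le1$, and Hölder's inequality with $\sum w_i\le C\log N$ if $q>1$. Since $q>1/2$, we have $\int w_i^{\min(q,1)}dE'\le C\eta$. Hence
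$$\int_{|E'-E|\le r/2}\mathcal X(E')^q\,dE'\le C(\log N)^q\,\eta\mathcal T+C_r\eta^{2q}.$$
Take expectations and apply the first part, on a larger interval and with a smaller $\delta$. The term $\eta^{2q}$ is negligible. Since $g^2\gamma(E)$ is continuous and independent of $g$, the second part follows for $r\le r_0$. ∎

*Proof of Corollary 1.3.* Put $\tau(q)=(q-1)(1-q\gamma)$, and fix $0<b<\min(\delta/2,q-1/2)$. Then $\tau(q\pm b)=\tau(q)\pm b\alpha-b^2\gamma$.

The pairs with $|\psi_i(a)|^2$ outside the stated range contribute to $\mathcal I_q$ at most
$$N^{b\alpha-b\delta\gamma}\,\mathcal I_{q+b}+N^{-b\alpha-b\delta\gamma}\,\mathcal I_{q-b}.$$
By Theorem 1.2 for $q$ and $q\pm b$, with a small enough tolerance, this is at most $N^{-b\delta\gamma/4}\mathcal I_q$. Each remaining pair has $|\psi_i(a)|^{2q}$ between $N^{-q\alpha-q\delta\gamma}$ and $N^{-q\alpha+q\delta\gamma}$. The estimate for $\mathbb E\mathcal N$ follows, because
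$$q\alpha-\tau(q)=1-q^2\gamma=1-\frac{(\alpha-1-\gamma)^2}{4\gamma}.\qquad∎$$
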